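\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4,indentfirst}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Ass}[Thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}

\begin{document}

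\title{Quasi-periodic solutions near the domain boundary and the failure of
ergodicity for $N$-vortex Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Onsager's statistical theory of point vortices assumes that the Hamiltonian system
\[
  \ka_j\dot z_j=-i\nabla_{z_j}H(z),\quad j=1,\dots,N,
\]
of $N$ vortices in a bounded domain $\Om\subset\C$ is ergodic on its energy
surfaces. We disprove this for every smooth bounded domain, every $N\ge3$, all
nonzero vorticities, and every value of the energy. Each energy surface contains
a set of positive Liouville measure which consists of invariant $N$-tori, and on
these tori all vortices stay as close as we like to a prescribed component of
$\pa\Om$.

At low energy quasi-periodic motion is not rare. The invariant tori fill a
fraction of $\{H\le E\}$ that stays away from zero as $E\to-\infty$. If
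$|\ka_1|=\dots=|\ka_N|$, the lower limit of this fraction is at least
\[
  N!\prod_{k=1}^N\frac1{F_{k+2}-1},
\]
where $F_k$ are the Fibonacci numbers. This equals $1$, $3/4$, $3/7$ for
$N=2,3,4$.
\end{abstract}

{\bf MSC 2020:} Primary: 37J40; Secondary: 37A25, 37N10, 76B47

{\bf Key words:} point vortices; ergodic hypothesis; KAM tori; averaging;
boundary scaling

\section{Introduction}\label{sec:intro}

Let $\Om\subset\C$ be a bounded domain with smooth boundary. Point vortices
$z_1,\dots,z_N\in\Om$ with vorticities $\ka_1,\dots,\ka_N\in\R\setminus\{0\}$
obey the equations
\begin{equation}\label{eq:HS}
  \ka_j\dot z_j=-i\nabla_{z_j}H(z),\quad j=1,\dots,N, \tag{HS}
\end{equation}
on the space $\cF_N(\Om)$ of $N$-tuples of distinct points of $\Om$. We write the
Dirichlet Green function and the Robin function as
\[
  G(z,z')=-\frac1{2\pi}\log|z-z'|-g(z,z'),\qquad h(z)=g(z,z).
\]
Then the Kirchhoff--Routh Hamiltonian is
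\begin{equation}\label{eq:ham}
  H(z)=\sum_{j\ne k}\ka_j\ka_kG(z_j,z_k)-\sum_{j}\ka_j^2h(z_j)+V(z).
\end{equation}
In a simply connected domain $V=0$. If $\Om$ has holes, then $V$ accounts for the
circulations around them. It is a quadratic polynomial in the harmonic measures
of the boundary components, evaluated at the points $z_j$; see
\cite{Flucher,Lin}. The flow preserves $H$ and the volume, and almost every
solution exists for all time \cite{Donati}.

Onsager \cite{Onsager49} explained the large vortices of two-dimensional
turbulence by applying the microcanonical ensemble to \eqref{eq:HS}. The
boundedness of $\Om$ is essential for his argument, since it makes the phase
volume finite. The resulting equilibrium theory has been developed rigorously, for
instance in \cite{CLMP,EyinkSpohn}. Its dynamical justification is the hypothesis
that \eqref{eq:HS} is ergodic on the energy surfaces; see the survey
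\cite{EyinkSreeni}. Numerical evidence has been reported against this hypothesis
\cite{WeissMcW} and in its favor \cite{Esler}.

The usual way to disprove ergodicity is to find a nearly integrable part of phase
space and to apply KAM theory. In a domain without symmetry this is difficult,
because no first integral besides $H$ is available, and because a prescribed
energy does not supply a small parameter.

The closest earlier result is due to Khanin \cite{Khanin}. In the whole plane he
obtained quasi-periodic motions of positive measure for any number of vortices,
by adding the vortices one at a time at larger and larger distances. Related
constructions are in \cite{CellettiFalcolini,Lim}, and ergodic averages in the
plane are studied in \cite{CagliotiCecchini}. One may think of shrinking Khanin's
hierarchy and placing it inside a domain. But such a cluster requires conditions
on the partial sums of the vorticities, and for vortices of one sign it has very
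high energy. For two vortices in a general domain, F\'ejoz and Wang
\cite{FejozWang} have recently described the energy levels. They show that a pair
of equal signs does not approach the boundary even asymptotically, and in suitable
domains they reduce its dynamics at high energy to a twist map. For $N\ge3$ in a
general bounded domain we know of no result that treats a prescribed energy and
arbitrary vorticities, and of no lower bound for the proportion of regular
motions.

We prove that for $N\ge3$ the ergodic hypothesis fails in every smooth bounded
domain, for all vorticities, and on every energy surface. We also prove that for
every $N\ge2$ a definite fraction of the phase volume at low energy is
quasi-periodic.

Our starting point is an idea of Bartsch, Dai and Gebhard \cite{BDG}. They stretch
the distance to a boundary component and rescale time. In the limit the vortices
decouple, and each one slides along the boundary, driven by its mirror image. From
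one orbit of this limit system they obtain periodic solutions in which identical
vortices follow each other on the same curve. We use that the limit system is
integrable and has twist. On an invariant $N$-torus the vortices have different
speeds and overtake each other again and again, so they cannot be kept apart as in
\cite{BDG}. We give each vortex its own scale, average the encounters to all
orders, and pass to a finite covering on which the scales become equal. There the
classical KAM theorem applies. A tight pair of vortices of the same sign adjusts
the energy to any given value.

Several ingredients have well known models. Invariant curves near a boundary go
back to Lazutkin's work on billiards \cite{Lazutkin}. Averaging over fast angles
before applying KAM theory is the method of Arnold \cite{Arnold}; see also
Neishtadt \cite{Neishtadt}. Rom-Kedar and Turaev \cite{RKT} used choreographies to
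disprove ergodicity for repelling particles at high energy. Our volume estimate
combines Onsager's electrostatic inequality \cite{Onsager39} with the nearest
neighbor decomposition of Gunson and Panta \cite{GunsonPanta}.

Section~\ref{sec:results} contains the precise statements. In
Section~\ref{sec:prelim} we introduce the scaled variables and the function
spaces. The two theorems are proved in Sections~\ref{sec:tori} and
\ref{sec:volume}. The boundary estimates for the Green function are verified in
Section~\ref{sec:green}.

\section{Statement of results}\label{sec:results}

Throughout, $\Om$ is bounded with $\cC^\infty$ boundary, $N\ge2$, and
$\T=\R/2\pi\Z$. The system \eqref{eq:HS} is Hamiltonian for the form
$\omega=\sum_j\ka_j\,dA(z_j)$, where $dA$ is the area form. About $V$ we only need
the following property, which holds in the cases described above.

\begin{Ass}\label{ass}
$V\in\cC^\infty(\overline\Om^N)$, and $V(z)$ does not change when one of the
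points $z_j$ moves along a component of $\pa\Om$ while the others are fixed.
\end{Ass}

The Liouville measure $d\vol/dH$ is defined on the regular part of the energy
surface $\{H=E\}$. The flow is ergodic there if every measurable invariant set is
null or has null complement. By a \emph{KAM torus} we mean an embedded invariant
Lagrangian $N$-torus on which the flow is smoothly conjugate to a linear flow with
rationally independent frequencies.

\begin{Thm}\label{thm:main}
Let Assumption~\ref{ass} hold, let $\Ga$ be a component of $\pa\Om$, and let
$\delta>0$. Suppose that one of the following conditions is satisfied.

\noindent (1) Two of the vorticities have the same sign, and $E\in\R$ is arbitrary.

\noindent (2) The vorticities are arbitrary, and $E$ is below a constant $E_0$
that depends on $\Om$, $V$, $\delta$ and the vorticities.

\noindent Then $\{H=E\}$ contains a compact union of KAM tori which has positive
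Liouville measure, and on which $\dist(z_j,\Ga)<\delta$ for all $j$. In
particular, for $N\ge3$ the flow is not ergodic on any energy surface.
\end{Thm}

Let $v(E)$ be the volume of $\{H\le E\}$, and let $v_*(E)$ be the inner volume of
the part of this set that is covered by KAM tori. The Fibonacci numbers are
normalized by $F_1=F_2=1$.

\begin{Thm}\label{thm:fraction}
Let Assumption~\ref{ass} hold.

\noindent (1) For all nonzero vorticities,
$\displaystyle\liminf_{E\to-\infty}v_*(E)/v(E)>0$.

\noindent (2) If $|\ka_1|=\dots=|\ka_N|$, with arbitrary signs, then
\[
  \liminf_{E\to-\infty}\frac{v_*(E)}{v(E)}\ \ge\ p_N:=N!\prod_{k=1}^N\frac1{F_{k+2}-1}.
\]
Thus $p_2=1$, $p_3=3/4$, $p_4=3/7$, $p_5=5/28$.
\end{Thm}

\begin{Rem}\rm
a) On the tori of Theorem~\ref{thm:main} the distances to $\Ga$ are of order
$\eps,\eps^2,\eps^4,\dots$. In case (1) the innermost of these layers is occupied
by a tight pair. So even at very high energy, where Onsager's theory predicts
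large vortices in the interior, there is a set of positive measure of solutions
that never leave a thin boundary layer. Letting $\delta\to0$ in case (1) gives
infinitely many disjoint invariant sets of positive measure on each energy
surface.

b) The proof shows that $v(E)$ is comparable to
$|E|^{n-1}\exp(2\pi E/\max_j\ka_j^2)$ as $E\to-\infty$, where $n$ is the number of
vortices with maximal $|\ka_j|$. Hence the volume of $\{H\le E\}$ is concentrated
in an energy shell of bounded width, and Theorem~\ref{thm:fraction} is a statement
about the microcanonical ensemble.

c) The only case that Theorem~\ref{thm:main} leaves open is that of two vortices
of opposite signs with $E\ge E_0$. We do not claim that $p_N$ is sharp for
$N\ge3$. Since $p_N\to0$, our results do not exclude that ergodicity holds
approximately as $N\to\infty$.
\end{Rem}

\begin{Ex}\rm
In the unit disk put $y_j=\frac12(1-|z_j|^2)$. Then
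\[
  H=\frac1{2\pi}\sum_j\ka_j^2\log(2y_j)
   +\frac1{4\pi}\sum_{j\ne k}\ka_j\ka_k\log\Big(1+\frac{4y_jy_k}{|z_j-z_k|^2}\Big).
\]
The first sum is integrable. If $y_k\ll y_j$, the interaction is of order
$y_k/y_j$, and it is concentrated where $|z_j-z_k|=O(y_j)$. In the disk
$\sum_j\ka_jy_j$ is conserved, so two vortices are integrable, in agreement with
$p_2=1$. For two vortices of equal absolute strength, Theorem~\ref{thm:fraction}
says that in every other domain the relative volume of non-quasi-periodic motion
tends to zero as $E\to-\infty$.
\end{Ex}

The picture of the example persists in general. Let $\Ga$ be a component of
$\pa\Om$ of length $L$, oriented so that $\Om$ lies on its left, and let
$d(z)=\dist(z,\pa\Om)$. For $z$ near $\Ga$ let $L\theta/2\pi$ be the arc-length
parameter of the nearest point of $\Ga$, let $\mathfrak k$ be the curvature there,
and put
\[
  y=\frac L{2\pi}\Big(d-\frac12\mathfrak k\,d^2\Big).
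\]
Then $(\theta,y)\in\T\times[0,y_0]$ are smooth coordinates on a closed
\emph{collar} of $\Ga$, and $dA=d\theta\wedge dy$. For two points $z,z'$ of the
same collar we use the variables $(\theta,u,y,y')$, where $z=(\theta,y)$,
$z'=(\theta+u,y')$ and $|u|\le\pi$. Given $r>0$, the symbol $\cD$ denotes any
finite product of the operators $\pa_\theta$, $r\pa_u$, $r\pa_y$, $r\pa_{y'}$.

\begin{Prop}\label{prop:green}
Let $A\ge1$, let $r$ be small, and in (2), (3) assume $r/A\le y\le Ar$. The
constants $C$ below depend only on $\Om$, $A$ and $\cD$.

\noindent (1) On the collar, $h=-\frac1{2\pi}\log y+\mathrm{const}+y\beta$ with a
smooth function $\beta$.

\noindent (2) If $y'/r$ is sufficiently small, then $G=(y'/r)\,\widetilde G$ with
$|\cD\widetilde G|\le Cr^2/(u^2+r^2)$.

\noindent (3) If $r/A\le y'\le Ar$ and $|u|\le r$, then $|\cD g|\le C$ for every
nonempty product $\cD$.
\end{Prop}

We also use the standard fact that $G$ is smooth on
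$\overline\Om\times\overline\Om$ away from the diagonal.

\section{Preliminaries}\label{sec:prelim}

\subsection{The scaling idea}\label{sec:scal}

By Proposition~\ref{prop:green}(1), a single vortex near $\Ga$ satisfies
$\dot\theta=\ka/(2\pi y)+O(1)$ and $\dot y=O(y)$. Put $y=rx$, measure time in
units of $r$, and let $r\to0$. This gives
\[
  \theta'=\frac{\ka}{2\pi x},\qquad x'=0,
\]
which up to notation is the limit system of \cite{BDG}. We apply this scaling with
a different $r$ for each vortex, in two arrangements.

\medskip
\noindent{\it Case I.} There are $p\ge0$ vortices, called spectators, whose
position $q\in M=\cF_p(\Om)$ stays in a compact set. The other $n=N-p$ vortices
are renumbered $z_1,\dots,z_n$. They lie in the collars of components
$\Ga_1,\dots,\Ga_n$, which need not be distinct. We put $l=n$.

\medskip
\noindent{\it Case II.} There are no spectators, and two vortices $z^+,z^-$ have
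vorticities with $\ka_+\ka_->0$. We put $n=N$, $l=N-1$, call the other vortices
$z_1,\dots,z_{l-1}$, and set
\[
  \ka_l=\ka_++\ka_-,\qquad z_l=\frac{\ka_+z^++\ka_-z^-}{\ka_l},\qquad w=z^+-z^-.
\]
The points $z_1,\dots,z_l$ lie in the collar of one component $\Ga$.

\medskip
Fix $\nu>0$. For $\eps\to0$ we consider scales $r_k=\eps^{a_k}$, $1\le k\le n$.
The exponents may depend on $\eps$, but they remain bounded. With $a_0=a_{-1}=0$ we
require
\begin{equation}\label{eq:fib}
  a_k\ge a_{k-1}+a_{k-2}+\nu\qquad\text{for }1\le k\le l,
\end{equation}
and in Case II also
\begin{equation}\label{eq:pair}
  a_n\ge2(a_l+a_{l-1}+\nu).
\end{equation}
Condition \eqref{eq:fib} has a simple meaning. The time $r_k$ which $z_k$ needs
for one revolution is short compared with the time $r_{k-1}r_{k-2}$ which $z_{k-1}$
needs to pass $z_{k-2}$.

Let $(\theta_k,y_k)$ be the collar coordinates of $z_k$. We define new variables
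$(\ph,x)\in\T^n\times(0,\infty)^n$ by
\[
  \theta_k=\ph_1+\dots+\ph_k,\qquad \ka_kr_kx_k=\sum_{j=k}^l\ka_jy_j
  \qquad(1\le k\le l),
\]
and by $w=\sqrt{r_nx_n}\,e^{i\ph_n}$ in Case II. Thus
\begin{equation}\label{eq:yk}
  y_k=r_kx_k-\frac{\ka_{k+1}}{\ka_k}r_{k+1}x_{k+1}\quad(k<l),\qquad y_l=r_lx_l .
\end{equation}
Over any compact set of values of $x$ these are coordinates when $\eps$ is small.
Since $\ka_+dA(z^+)+\ka_-dA(z^-)=\ka_l\,dA(z_l)+(\ka_+\ka_-/\ka_l)\,dA(w)$, we have
\[
  \omega=\omega_M+\sum_{k=1}^n\la_kr_k\,d\ph_k\wedge dx_k,
\]
where $\la_k=\ka_k$ for $k\le l$, and $\la_n=-\ka_+\ka_-/(2\ka_l)$ in Case II. The
Poisson bracket is
\begin{equation}\label{eq:bracket}
  \{f,\chi\}=\{f,\chi\}_M+\sum_{k=1}^n\frac1{\la_kr_k}
  \big(\pa_{\ph_k}f\,\pa_{x_k}\chi-\pa_{x_k}f\,\pa_{\ph_k}\chi\big).
\end{equation}
The integrable limit Hamiltonian is
\[
  H_0(x)=\sum_{k=1}^nc_k\log x_k,\qquad c_k=\frac{\ka_k^2}{2\pi}\quad(k\le l),
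  \qquad c_n=-\frac{\ka_+\ka_-}{2\pi}\quad\text{in Case II}.
\]

\subsection{The function space setting}

The derivative $\pa_{\ph_k}$ moves $z_k,\dots,z_l$ simultaneously. It therefore
detects only their encounters with $z_1,\dots,z_{k-1}$, whose angular width is at
least of order $r_{k-1}$. Accordingly we put
\[
  b_k=a_{k-1}\quad(k\le l),\qquad b_n=0\quad\text{in Case II},\qquad
  \mu_k=\nu+\max_{i\le k}b_i .
\]
From \eqref{eq:fib} and \eqref{eq:pair} we get
\begin{equation}\label{eq:gap}
  a_k\ge\nu,\qquad a_k\ge a_i+b_i+\nu\quad\text{for }1\le i<k\le n.
\end{equation}

We consider families $f=f_\eps$ of smooth functions of $(q,x,\ph)$. All estimates
are meant for small $\eps$, locally uniformly in $(q,x)\in M\times(0,\infty)^n$.
We write $f\in S^\mu$ if
\[
  \sup_\ph|\pa_{q,x}^\alpha\pa_\ph^\gamma f|\le C_{\alpha\gamma}\,\eps^{\mu-b\cdot\gamma}
  \qquad\text{for all }\alpha,\gamma.
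\]
We write $f\in T_k^\mu$ if the same bounds hold for
$\int_\T|\pa_{q,x}^\alpha\pa_\ph^\gamma f|\,d\ph_k$, uniformly in the other angles.
A family is \emph{negligible} if it belongs to $S^\mu$ for every $\mu$. Since
$\sup|f|\le\int_\T(|f|+|\pa_{\ph_k}f|)\,d\ph_k$, we have
\begin{equation}\label{eq:rules}
  S^\mu\subset T_k^\mu\subset S^{\mu-b_k},\qquad
  S^\mu\cdot T_k^{\mu'}\subset T_k^{\mu+\mu'} .
\end{equation}
If $f\in T_k^\mu$, then its mean $\langle f\rangle$ over $\ph_k$ belongs to
$S^\mu$, and so does the primitive $\int_0^{\ph_k}(f-\langle f\rangle)\,d\ph_k$.

A series whose terms have orders tending to infinity has an asymptotic sum in these
classes, unique up to a negligible family. As in Borel's lemma, one sums the first
$I(\eps)$ terms with $I(\eps)\to\infty$ sufficiently slowly. This preserves
independence of a variable.

\begin{Lem}\label{lem:structure}
In both cases
\begin{equation}\label{eq:structure}
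  H=\sum_{k=1}^nc_k\log r_k+H_M(q)+H_0(x)+R_0+R_1+\dots+R_n .
\end{equation}
Here $R_0\in S^\nu$ is independent of $\ph$, and $R_k\in T_k^{\mu_k}$ is
independent of $\ph_{k+1},\dots,\ph_n$. Up to an additive constant, $H_M$ is the
Hamiltonian \eqref{eq:ham} of the spectators with the potential
$V(q,\Ga_1,\dots,\Ga_n)$. If $p=0$, it is a constant. It does not depend on $\eps$.
\end{Lem}

\begin{proof}
Consider Case I. By Proposition~\ref{prop:green}(1),
$-\ka_k^2h(z_k)=c_k\log y_k+\mathrm{const}-\ka_k^2y_k\beta(z_k)$. By \eqref{eq:yk},
the function $\log y_k-\log(r_kx_k)$ depends only on $x$ and lies in $S^\nu$. These
differences make up $R_0$.

The notation $V(q,z_1,\dots,z_k,\Ga_{k+1},\dots,\Ga_n)$ makes sense by
Assumption~\ref{ass}. Hence $V-V(q,\Ga_1,\dots,\Ga_n)$ is a telescoping sum whose
$k$-th term is $y_k$ times a smooth function of $(q,z_1,\dots,z_k)$. The
interaction of $z_k$ with a spectator has the same form. So does its interaction
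with a vortex $z_j$, $j<k$, in another collar, and so does $y_k\beta(z_k)$. All
these terms lie in $S^{a_k}$, and we put them into $R_k$.

The remaining terms of $R_k$ are multiples of $G(z_j,z_k)$, where $j<k$ and
$\Ga_j=\Ga_k$. Apply Proposition~\ref{prop:green}(2) with $r=r_j$,
$\theta=\theta_j$ and $u=\ph_{j+1}+\dots+\ph_k$. For $i\le j$ the derivative
$\pa_{\ph_i}$ acts as $\pa_\theta$ and causes no loss. For $j<i\le k$ it acts as
$\pa_u$ and costs a factor $r_j^{-1}\le\eps^{-b_i}$. By \eqref{eq:yk}, derivatives
in $x$ cause no loss. Therefore
\[
  |\pa_x^\alpha\pa_\ph^\gamma G(z_j,z_k)|\le C\eps^{-b\cdot\gamma}\,
  \frac{r_jr_k}{u^2+r_j^2}.
\]
Integration over $\ph_k$ gives $G(z_j,z_k)\in T_k^{a_k}$. As
$a_k\ge a_{k-1}+\nu=\mu_k$, this settles Case I.

In Case II let $H'$ be the Hamiltonian of $z_1,\dots,z_l$ with the potential
$V(z_1,\dots,z_{l-1},z_l,z_l)$. Case I applies to $H'$. We have
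$H=H'+c_n\log(r_nx_n)+R_n$, where $R_n$ is a linear combination of the differences
\[
  G(z_j,z^\pm)-G(z_j,z_l)\quad(j<l),\qquad g(z^\pm,z^\pm)-g(z_l,z_l),\qquad
  g(z^+,z^-)-g(z_l,z_l),
\]
and of the corresponding difference for $V$. The collar coordinates of $z^\pm$
differ from those of $z_l$ by $\sqrt{r_n}$ times smooth functions of
$(\theta_l,y_l,x_n,\ph_n,\sqrt{r_n})$, and $\sqrt{r_n}\ll r_l$. We write each
difference as the integral of a derivative along the segment that joins these
coordinates. Proposition~\ref{prop:green}(2) with $r=r_j$ shows that the first
difference lies in $S^{a_n/2-a_j}$; the losses are counted as above.
Proposition~\ref{prop:green}(3) with $r=r_l$ shows that the differences for $g$ lie
in $S^{a_n/2-a_l}$. The difference for $V$ lies in $S^{a_n/2}$. Finally
$a_n/2-a_l\ge a_{l-1}+\nu=\mu_n$ by \eqref{eq:pair}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:tori}

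We first remove the angles from the Hamiltonian, to all orders in $\eps$.

\begin{Lem}\label{lem:average}
Over any compact subset of $M\times(0,\infty)^n$ there is, for small $\eps$, a
symplectic embedding $\Psi$ which changes $(q,x)$ by $O(\eps^\nu)$ and satisfies
\[
  H\circ\Psi=\sum_kc_k\log r_k+H_M(q)+H_0(x)+\overline R(q,x)+R_\infty(q,x,\ph),
\]
where $\overline R\in S^\nu$ and $R_\infty$ is negligible.
\end{Lem}

\begin{proof}
We eliminate $\ph_n,\ph_{n-1},\dots,\ph_1$ in this order. Suppose that $H$ has the
form \eqref{eq:structure} with $R_{k+1}=\dots=R_n=0$, apart from a negligible term
which we set aside. During this step all functions are independent of
$\ph_{k+1},\dots,\ph_n$, so only the indices $i\le k$ contribute to
\eqref{eq:bracket}. Write $T^\mu=T_k^\mu$, and define the class of generators
\[
  \cG^\mu=\{\chi\in S^{\mu+a_k}:\ \pa_{\ph_k}\chi\in T^{\mu+a_k}\}.
\]

{\it Brackets.} Let $\chi\in\cG^\mu$. By \eqref{eq:gap} and \eqref{eq:rules},
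\begin{equation}\label{eq:b1}
  \{f,\chi\}\in T^{\mu'+\mu-b_k}\qquad\text{for }f\in T^{\mu'} .
\end{equation}
Indeed, the term with index $i$ in \eqref{eq:bracket} has order
$\mu'+\mu+a_k-a_i-b_i$, and $\{f,\chi\}_M$ has order $\mu'+\mu+a_k$. Moreover,
\begin{equation}\label{eq:b2}
  \{H,\chi\}+\frac{c_k}{\la_kr_kx_k}\,\pa_{\ph_k}\chi\in T^{\mu+\nu},
  \qquad\text{hence}\quad \{H,\chi\}\in T^\mu.
\end{equation}
To see this, put $f=H_M+H_0-c_k\log x_k+R_0+\dots+R_{k-1}$. This function is
independent of $\ph_k$. Since $R_j\in S^{\mu_j-b_j}\subset S^\nu$ for $j\ge1$, and
$R_0\in S^\nu$, we have $f\in S^0$ and $\pa_{x_k}f\in S^\nu$. In $\{f,\chi\}$ the
term with index $k$ is $-(\la_kr_k)^{-1}\pa_{x_k}f\,\pa_{\ph_k}\chi\in T^{\mu+\nu}$.
The other terms lie in $S^{\mu+\nu}$ by \eqref{eq:gap}. Finally
$\{R_k,\chi\}\in T^{\mu+\nu}$ by \eqref{eq:b1}, because $\mu_k-b_k\ge\nu$. This
proves \eqref{eq:b2}.

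Consequently, an iterated bracket of $H$ with $j$ generators from $\cG^{\mu_k}$,
one of which belongs to $\cG^\mu$ with $\mu\ge\mu_k$, lies in $T^{\mu+(j-1)\nu}$.
With $\ad_\chi f=\{f,\chi\}$, the Lie series
$\cE(\chi)=\sum_j\ad_\chi^jH/j!$ is therefore an asymptotic series for
$\chi\in\cG^{\mu_k}$, and
\begin{equation}\label{eq:b3}
  \cE(\chi+\chi')-\cE(\chi)+\frac{c_k}{\la_kr_kx_k}\,\pa_{\ph_k}\chi'\in T^{\mu+\nu}
  \qquad\text{for }\chi'\in\cG^\mu,\ \mu\ge\mu_k .
\end{equation}

{\it The generator.} We construct $\chi_i\in\cG^{\mu_k}$ such that
\[
  \cE(\chi_i)=H-R_k+P_i+Q_i,
\]
where $P_i\in S^{\mu_k}$ is independent of $\ph_k$, and $Q_i\in T^{\mu_k+i\nu}$.
Start with $\chi_0=P_0=0$ and $Q_0=R_k$. Given $\chi_i$, put
\[
  \chi_{i+1}-\chi_i=\frac{\la_kr_kx_k}{c_k}\int_0^{\ph_k}\big(Q_i-\langle Q_i\rangle\big)\,d\ph_k
  \in\cG^{\mu_k+i\nu},\qquad P_{i+1}=P_i+\langle Q_i\rangle .
\]
Then $Q_{i+1}\in T^{\mu_k+(i+1)\nu}$ by \eqref{eq:b3}. Let $\chi$ and $P$ be the
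asymptotic sums of these increments. Using \eqref{eq:b3} once more, we see that
$\cE(\chi)-(H-R_k+P)$ is negligible.

{\it The flow.} Let $\Phi^t$ be the Hamiltonian flow of $\chi$. Consider the
variables $q$, $x$ and $\eps^{-b_i}\ph_i$, $i\le k$. They satisfy a closed system,
whose right hand side is $O(\eps^\nu)$ together with all its derivatives. This
follows from \eqref{eq:gap} and $\mu_k-b_k\ge\nu$. The angles $\ph_i$ with $i>k$
are obtained by a quadrature. Hence $\Phi^t$ is defined for $0\le t\le1$, it changes
$(q,x)$ by $O(\eps^\nu)$, and each of its derivatives is bounded by some power of
$1/\eps$. In particular, composition with $\Phi^t$ preserves negligible families.
Taylor's formula gives
\[
  H\circ\Phi^1-\sum_{j<J}\frac{\ad_\chi^jH}{j!}
  =\int_0^1\frac{(1-t)^{J-1}}{(J-1)!}\,(\ad_\chi^JH)\circ\Phi^t\,dt .
\]
Any fixed derivative of the right hand side is $O(\eps^{J\nu-C})$, with $C$
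independent of $J$. Therefore $H\circ\Phi^1-\cE(\chi)$ is negligible.

We have replaced $R_k$ by $P\in S^{\mu_k}$, which is independent of
$\ph_k,\dots,\ph_n$. For $k>1$ we add $P$ to $R_{k-1}$, which is allowed because
$S^{\mu_k}\subset T_{k-1}^{\mu_{k-1}}$. For $k=1$ we add it to $R_0$. The
composition of the $n$ time-one maps is $\Psi$.
\end{proof}

The frequencies of the averaged system are of the very different orders $1/r_k$.
They become comparable on a finite covering.

\begin{Prop}\label{prop:cover}
Let $M_0\subset M$ be compact, and let $D\subset(0,\infty)^n$ be a compact box. For
small $\eps$ there is a map
$\Pi_\eps=\iota_\eps\circ\pi_\eps:M_0\times\T^n\times D\to\cF_N(\Om)$ with the
following properties.

\noindent (1) $\pi_\eps(q,\psi,X)=(q,m_1\psi_1,\dots,m_n\psi_n,X)$ with nonzero
integers $m_k$, and $\iota_\eps$ is an embedding.

\noindent (2) $\Pi_\eps^*\omega=\omega_M+\sum_kd\psi_k\wedge dX_k$.

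\noindent (3) $H\circ\Pi_\eps-\sum_kc_k\log r_k\to H_M(q)+H_0(X)$ in $\cC^s$, for
every $s$.

\noindent (4) The coordinates $(q,x)$ of $\Pi_\eps(q,\psi,X)$ are $(q,X)+o(1)$.
\end{Prop}

\begin{proof}
Let $m_k$ be an integer nearest to $1/(\la_kr_k)$, so that $m_k\la_kr_k\to1$.
Substitute $\ph_k=m_k\psi_k$ and $x_k=X_k/(m_k\la_kr_k)$, and then apply $\Psi$.
This gives (1), (2) and (4). For (3), note that $\overline R$ does not depend on
the angles and tends to zero with all derivatives. The derivatives of $R_\infty$
are multiplied by powers of the $m_k$. These are bounded by powers of $1/\eps$, so
$R_\infty$ still tends to zero in $\cC^s$.
\end{proof}

We can now use the KAM theorem in its classical form, for a fixed unperturbed
Hamiltonian.

\begin{Thm}[Kolmogorov, Arnold, Moser; see P\"oschel \cite{Poschel}]\label{thm:KAM}
Let $D\subset\R^N$ be a compact box, let $K_0$ be real analytic near $D$ with
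$\det K_0''\ne0$ on $D$, and let $\delta>0$. There are an integer $s$ and $\eta>0$
with the following property. If $K\in\cC^\infty(\T^N\times D)$ and
$\|K-K_0\|_{\cC^s}<\eta$, then $\T^N\times D$ contains a compact set of relative
volume at least $1-\delta$ which is a union of invariant smooth Lagrangian graphs
over $\T^N$. On each of them the Hamiltonian flow of $K$ is smoothly conjugate to a
Diophantine linear flow.
\end{Thm}

\begin{Lem}\label{lem:descend}
Let $\Pi=\iota\circ\pi:\T^N\times D\to\cF_N(\Om)$ have properties (1) and (2) of
Proposition~\ref{prop:cover}, without spectators. Let $\Lambda$ be an invariant
Lagrangian graph on which the flow of $H\circ\Pi$ is smoothly conjugate to a
Diophantine linear flow. Then $\Lambda$ is invariant under the deck transformations
of $\pi$, and $\Pi(\Lambda)$ is a KAM torus.
\end{Lem}

\begin{proof}
Write $\Lambda=\{X=X_0+\nabla f(\psi)\}$. A deck transformation is a translation in
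$\psi$ and commutes with the flow. It maps $\Lambda$ to an invariant graph
$\{X=X_0+\nabla f(\psi+\tau)\}$. The two graphs meet over a critical point of
$f(\cdot+\tau)-f$. Since every orbit is dense in either of them, they coincide.
Homeomorphisms that commute with a minimal linear flow are translations. So the
quotient of $\Lambda$ is an embedded torus which again carries a minimal linear
flow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use no spectators, so $H_M$ is a constant and $n=N$. We put all vortices near
$\Ga$ and take $\nu=\frac12$ and $a_k=2^{k-1}$ for $k\le l$. Then \eqref{eq:fib}
holds. We arrange that
\begin{equation}\label{eq:energy}
  \sum_{k=1}^Nc_k\log r_k+H_M=E .
\end{equation}
Under condition (2) we use Case I. Then \eqref{eq:energy} determines $\eps$, and
$\eps\to0$ as $E\to-\infty$. Under condition (1) we use Case II, with $E$ fixed and
$\eps\to0$. Then \eqref{eq:energy} determines
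\[
  a_N=\frac1{|c_N|}\sum_{k\le l}c_ka_k+o(1)\ge4a_l+o(1),
\]
because $(\ka_++\ka_-)^2\ge4\ka_+\ka_-$. Hence \eqref{eq:pair} holds for small
$\eps$. The same inequality shows that
\begin{equation}\label{eq:sumc}
  c_1+\dots+c_N>0
\end{equation}
in Case II. In Case I this is obvious.

By Proposition~\ref{prop:cover}, $H\circ\Pi_\eps-E\to H_0$ in every $\cC^s$. Write
$X=(X',X_N)$, and let $D'$ be a small box around $X'=(1,\dots,1)$. Over $D'$ the
level $\{H\circ\Pi_\eps=E\}$ is a graph $X_N=f_\eps(\psi,X')$, and
\[
  f_\eps\to f_0(X')=\prod_{j<N}X_j^{-\gamma_j}\quad\text{in every }\cC^s,
  \qquad\gamma_j=\frac{c_j}{c_N}.
\]
At $X'=(1,\dots,1)$ the Hessian of $f_0$ is
$(\gamma_i\gamma_j+\gamma_i\delta_{ij})$. Its determinant is
$(1+\sum_j\gamma_j)\prod_j\gamma_j$, which is not zero by \eqref{eq:sumc}. We choose
$D'$ so small that $\det f_0''\ne0$ on $D'$.

Put $K_\eps=X_N-f_\eps(\psi,X')$ and $K_0=X_N-f_0(X')$. The Hessian of $e^{K_0}$ has
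the determinant $e^{NK_0}\det(-f_0'')\ne0$. So for small $\eps$,
Theorem~\ref{thm:KAM} applies to $e^{K_\eps}$ on $\T^N\times D'\times[0,2]$. It
yields a compact union of invariant graphs of positive volume. Each graph lies in a
level of $K_\eps$, where the flows of $K_\eps$ and $e^{K_\eps}$ differ by a constant
time factor. By Fubini's theorem, the graphs in one level $\{K_\eps=c\}$ fill a set
of positive measure in that level. Translation in $X_N$ commutes with the flow of
$K_\eps$. Hence the same is true for the level $\{K_\eps=0\}$, which lies in
$\{H\circ\Pi_\eps=E\}$.

On this level the flow of $H\circ\Pi_\eps$ is a smooth time change of the flow of
$K_\eps$. A smooth time change of a Diophantine linear flow is smoothly conjugate to
a linear flow with a proportional frequency vector. By Lemma~\ref{lem:descend} the
images under $\Pi_\eps$ are KAM tori. Their union is compact and has positive
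Liouville measure, since $\Pi_\eps$ is a local diffeomorphism. On it all vortices
are within $O(\eps)$ of $\Ga$.

If the flow were ergodic, almost every orbit would be dense in the regular part of
$\{H=E\}$. This is impossible for an orbit on an $N$-torus, as $N<2N-1$. Finally,
among $N\ge3$ vorticities two have the same sign.
\end{proof}

\section{Proof of Theorem~\ref{thm:fraction}}\label{sec:volume}

Multiplying the vorticities by a constant and $V$ by its square only rescales
energy and time. So we may assume $\max_j|\ka_j|=1$. Let $n$ be the number of
vortices with $|\ka_j|=1$, and put $T=-2\pi E\to\infty$.

\begin{Lem}\label{lem:upper}
We have $v(E)=O(T^{n-1}e^{-T})$. If $n=N$, then apart from a set of volume
$O(T^{N-2}e^{-T})$ the set $\{H\le E\}$ is contained in
$\{\prod_jd(z_j)\le Ce^{-T}\}$.
\end{Lem}

\begin{proof}
Let $\varrho_j=\min\{d(z_j),\frac12\min_{k\ne j}|z_j-z_k|\}$. Spread the charge
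$\ka_j$ uniformly over the circle of radius $\varrho_j/2$ around $z_j$. The Green
energy of the resulting measure is nonnegative. By the mean value property it equals
$H-V-\frac1{2\pi}\sum_j\ka_j^2\log(\varrho_j/2)$. Hence
\begin{equation}\label{eq:onsager}
  \prod_j\varrho_j^{\ka_j^2}\le Ce^{-T}\qquad\text{on }\{H\le E\}.
\end{equation}

Draw an arrow from $j$ to $\pa\Om$ if $\varrho_j=d(z_j)$, and to its nearest
neighbor otherwise. We ignore ties, which form a null set. Then all cycles have
length two. For each of the finitely many patterns of arrows we make the following
volume preserving linear change of variables.

\begin{itemize}
\item If $j\to\pa\Om$, we keep $z_j$. Its factor in \eqref{eq:onsager} is
$d(z_j)^{\ka_j^2}$. Put $\alpha=\ka_j^2$.
\item If $j\to k$ but not $k\to j$, we use $z_j-z_k$. Up to a constant its factor is
$|z_j-z_k|^{\ka_j^2}$. Put $\alpha=\ka_j^2/2$.
\item If $j\leftrightarrow k$, we use $z_k$ and $z_j-z_k$. Up to a constant the
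joint factor is $|z_j-z_k|^{\ka_j^2+\ka_k^2}$. Put $\alpha=(\ka_j^2+\ka_k^2)/2$.
\end{itemize}

The new variables range over bounded sets, and different factors depend on
different variables. The set on which a factor is at most $e^{-s}$ has area
$O(e^{-s/\alpha})$, and always $\alpha\le1$. Let $m$ be the number of factors with
$\alpha=1$. Summing over the integer parts of the logarithms of the factors, we
find that \eqref{eq:onsager} defines a set of volume $O(T^{\max(m,1)-1}e^{-T})$.
Now $m\le n$, and equality holds only if all vortices with $|\ka_j|=1$ point to
$\pa\Om$. This proves both claims.
\end{proof}

We apply Section~\ref{sec:tori} in Case I to the $n$ strongest vortices, with
$\eps=e^{-T}$. For $\si\in\Z^n$ put $r_k=e^{-\si_k}$ and
\[
  B_\si=\{(z_1,\dots,z_n):\ z_k\text{ lies in the collar of }\Ga_k,\ \ 1\le y_k/r_k\le e\}.
\]
We call $\si$ \emph{admissible} if $\sum_k\si_k\le2T$ and $a=\si/T$ satisfies
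\eqref{eq:fib}. The exponents in Section~\ref{sec:tori} were allowed to depend on
$\eps$ in an arbitrary way. Therefore the conclusions of
Proposition~\ref{prop:cover} hold uniformly for all admissible $\si$.

\begin{proof}[Proof of Theorem~\ref{thm:fraction}(2)]
Here $n=N$. Take $D=[1,e]^N$ in Proposition~\ref{prop:cover}. The embedding
$\iota_\eps$ has constant Jacobian. By (2) and (4) of that proposition and by
\eqref{eq:yk}, its image differs from $B_\si$ by a set of relative volume $o(1)$.
Since $\det H_0''\ne0$, Theorem~\ref{thm:KAM} and Lemma~\ref{lem:descend} give:
\begin{equation}\label{eq:box}
  \text{KAM tori cover a fraction $1-o(1)$ of $B_\si$, uniformly for admissible $\si$.}
\end{equation}

Fix a small $\nu$ and a large $K$. Let $W$ be the set of configurations in which
every vortex lies in some collar, and the numbers $s_j=-\log y_j$ satisfy
\[
  s_j\ge\nu T,\qquad|s_j-s_k|\ge\nu T\quad(j\ne k),\qquad\sum_js_j\le T+K .
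\]
In the collars $y$ is comparable to $d$, and $\{d\le e^{-s}\}$ has area $O(e^{-s})$.
So Lemma~\ref{lem:upper} and summation over the integer parts of the
$-\log d(z_j)$ give
\begin{equation}\label{eq:outside}
  \vol\big(\{H\le E\}\setminus W\big)\le C\big(\nu+e^{-K}+o(1)\big)T^{N-1}e^{-T},
\end{equation}
with $C$ independent of $\nu$ and $K$.

On $W$ all interactions tend to zero by Proposition~\ref{prop:green}. Thus
\[
  -2\pi H=\sum_js_j-C_\Ga+o(1),
\]
where $C_\Ga$ depends only on the components $\Ga_1,\dots,\Ga_N$ to which the
vortices are close. The volume element is $e^{-\sum s_j}\,ds\,d\theta$. Up to a
relative error $o(1)$, the set $W\cap\{H\le E\}$ is therefore described, for each
choice of components, by
\[
  T+C_\Ga\le\sum_js_j\le T+K .
\]
Its volume is at least $cT^{N-1}e^{-T}$, with $c>0$ independent of $\nu$ and $K$.
On it the vector $a=s/\sum_js_j$ is uniformly distributed over the standard simplex,
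from which a portion $O(\nu)$ has been removed.

Consider the cone on which the numbers
\[
  e_k=a_k-a_{k-1}-a_{k-2},\qquad1\le k\le N,\qquad a_0=a_{-1}=0,
\]
are positive. The map $a\mapsto(e_k)$ has determinant one, and
$a_k=\sum_{i\le k}F_{k-i+1}e_i$. Since $F_1+\dots+F_m=F_{m+2}-1$, we have
\[
  \sum_ka_k=\sum_i(F_{N-i+3}-1)\,e_i .
\]
So the cone occupies the fraction $\prod_{k=1}^N(F_{k+2}-1)^{-1}$ of the simplex.
Its $N!$ images under permutations are disjoint, and together they occupy the
fraction $p_N$. (This is the known probability that no three pieces of a randomly
broken stick form a triangle \cite{Verreault}.)

It follows that a fraction $p_N-O(\nu)-o(1)$ of $W\cap\{H\le E\}$ lies, after
renumbering the vortices, in boxes $B_\si$ with admissible $\si$. The boxes that
occur have total volume $O(T^{N-1}e^{-T})$. By \eqref{eq:box} and
\eqref{eq:outside},
\[
  \liminf_{E\to-\infty}\frac{v_*(E)}{v(E)}\ge p_N-C(\nu+e^{-K}).
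\]
Now let $\nu\to0$ and $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fraction}(1)]
We may assume $p=N-n\ge1$. The $p$ weaker vortices will be the spectators, and all
$\Ga_k$ are equal to one component $\Ga$. Let $s$ and $\eta$ be given by
Theorem~\ref{thm:KAM} for
\[
  K_0(X)=\frac1{2\pi}\sum_{j=1}^N\ka_j^2\log X_j,\qquad D=[1,e]^N,\qquad\delta=\tfrac14 .
\]

The Hamiltonian $H_M$ of the spectators is of the form \eqref{eq:ham} and satisfies
Assumption~\ref{ass}. We first apply Proposition~\ref{prop:cover} to $H_M$ itself,
with exponents $2^{k-1}$ and with a small parameter that is fixed once and for all.
This gives a map $\Pi':\T^p\times[1,e]^p\to M$ such that, up to a constant,
$H_M\circ\Pi'$ is within $\eta/2$ in $\cC^s$ of the corresponding part of $K_0$. Let
$M_0$ be the image of $\Pi'$.

Next we apply Proposition~\ref{prop:cover} to $H$, with this $M_0$ and an admissible
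$\si$. The map $\Pi=\Pi_\eps\circ(\Pi'\times\mathrm{id})$ is again a covering followed
by an embedding, as required in Lemma~\ref{lem:descend}. For large $T$ the function
$H\circ\Pi$ is, up to a constant, within $\eta$ of $K_0$. The image of $\Pi$ differs
from $M_0\times B_\si$ by a set of relative volume $o(1)$. Hence KAM tori cover at
least half of $M_0\times B_\si$.

By Lemma~\ref{lem:structure} we have $-2\pi H\ge\sum_k\si_k-C_1$ on $M_0\times B_\si$.
If $\nu$ is small, there are at least $cT^{n-1}$ admissible $\si$ with
$T+C_1\le\sum_k\si_k\le T+C_1+1$. The corresponding sets $M_0\times B_\si$ lie in
$\{H\le E\}$, they have disjoint interiors, and each has volume at least $ce^{-T}$.
Thus $v_*(E)\ge c'T^{n-1}e^{-T}$, and the claim follows from Lemma~\ref{lem:upper}.
\end{proof}

\section{Proof of Proposition~\ref{prop:green}}\label{sec:green}

Let $\Om'\supset\Om$ be the component of the complement of $\Ga$ in the Riemann
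sphere that contains $\Om$. By the Kellogg--Warschawski theorem
\cite[Chapter~3]{Pommerenke}, a Riemann map from the unit disk onto $\Om'$ extends to
a $\cC^\infty$ diffeomorphism of the closures. We write the variable in the disk as
$e^{i\zeta}$, $\zeta=s+it$, and obtain a conformal parametrization $z=f(\zeta)$ of a
neighborhood of $\Ga$ in $\overline\Om$, with $s\in\T$ and $t\ge0$ small. Both $s$ and
$t$ are smooth functions of $(\theta,y)$. The quotient $t/y$ is smooth and positive,
and $\theta\mapsto s(\theta,0)$ is a diffeomorphism of $\T$.

\begin{proof}[Proof of Proposition~\ref{prop:green}]
Put
\[
  Q_\pm=\sin^2\frac{s-s'}2+\sinh^2\frac{t\pm t'}2 .
\]
The Green function of $\Om'$ is
\[
  G'=\frac1{4\pi}\log\frac{Q_+}{Q_-}
    =\frac1{4\pi}\log\Big(1+\frac{\sinh t\,\sinh t'}{Q_-}\Big).
\]
The difference $G-G'$ is harmonic in each variable. By the maximum principle it is
bounded for $z,z'$ near $\Ga$, and it vanishes for $t=0$ and for $t'=0$. Odd
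reflection in both variables shows that
\[
  G=G'+tt'B(\zeta,\zeta')
\]
with a smooth function $B$. Near the diagonal it follows that
\begin{equation}\label{eq:g}
  g=-\frac1{4\pi}\log Q_+-\frac1{4\pi}\log\frac{|f(\zeta)-f(\zeta')|^2}{Q_-}-tt'B .
\end{equation}
Since $Q_-=|\sin\frac12(\zeta-\zeta')|^2$ and $f'\ne0$, the second term is smooth up
to the boundary.

On the diagonal \eqref{eq:g} reads $h=-\frac1{2\pi}\log(2|f'|\sinh t)-t^2B$. The
function $2|f'|\sinh t/y$ is smooth and positive. On $\Ga$ it has the constant value
$4\pi/L$, because $|f'|t/d\to1$ and $y/d\to L/2\pi$. This proves (1).

The functions $Q_\pm$ are smooth in $(\theta,u,y,y')$. For every $\theta$ they vanish
to second order at $u=y=y'=0$. Therefore
\begin{equation}\label{eq:Q}
  |\cD Q_\pm|\le C(u^2+r^2)\qquad\text{if }y,y'=O(r).
\end{equation}
In the situation of (2) we have $t-t'\ge cr$, and the distance of $s$ and $s'$ in $\T$
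is at least $c|u|-Cr$. Hence $Q_-\ge c(u^2+r^2)$. As $\sinh t\,\sinh t'$ is $yy'$
times a smooth function, \eqref{eq:Q} gives
\[
  Y:=\frac{\sinh t\,\sinh t'}{Q_-}=\frac{y'}r\,\widetilde Y,\qquad
  |\cD\widetilde Y|\le\frac{Cr^2}{u^2+r^2}.
\]
In particular $Y\ge0$ and all $\cD Y$ are bounded. Since $\log(1+Y)/Y$ is a smooth
function of $Y\ge0$, the function $G'$ has the form claimed in (2). So does $tt'B$,
because $r^2\le Cr^2/(u^2+r^2)$.

In the situation of (3) we have $Q_+\ge cr^2$, and $|\cD Q_+|\le Cr^2$ by
\eqref{eq:Q}. So $\cD\log Q_+$ is bounded for every nonempty product $\cD$, and (3)
follows from \eqref{eq:g}.
\end{proof}

\end{document}
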